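\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{examples}{Examples}
\numberwithin{equation}{section}
\newcommand{\T}{\mathcal T}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Quotients and retracts of Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper determines the metric quotient maps, or \emph{submetries}, between finite-dimensional Teichm\"uller spaces. Isometric embeddings between these spaces are understood \cite{A2,BS}. For the dual class of maps, the known classification assumes that the map is holomorphic and that the target has positive genus \cite{GG}.

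We show that a submetry is always holomorphic or anti-holomorphic, and that it either forgets marked points or computes a period. This proves a conjecture of Gekhtman and Greenfield, with its holomorphy hypothesis removed. A map that is a submersion along just one Teichm\"uller disk is less rigid. We construct one that disproves the conjecture of Gekhtman and Markovic on holomorphic retracts.

Our holomorphy theorem is dual to one that Antonakoudis proved by \emph{complexification} \cite{A1}: replace real geodesics by the complex geodesics containing them, and show that the resulting family of disks is trivial. Our tools come from $L^1$ geometry, dynamics on strata, and plane cubics.

\section{The setting}

Let $\Sigma_{g,n}$ be a closed oriented surface of genus $g$ with $n$ marked points. Its Teichm\"uller space $\T_{g,n}$ is a contractible complex manifold of dimension $3g-3+n$, which we always assume positive. The Teichm\"uller metric is complete and equals the Kobayashi metric \cite{Ro}. In dimension one it is the metric $|d\tau|/(2\im\tau)$ on the upper half-plane $\HH$.

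In dimension at least two, Royden and Earle--Kra showed that all isometries between Teichm\"uller spaces come from homeomorphisms of surfaces and from the exceptional isomorphisms $\T_{2,0}\cong\T_{0,6}$ and $\T_{1,2}\cong\T_{0,5}$ \cite{Ro,EK}.

Each real geodesic lies in a unique holomorphic isometric copy of $\HH$, its \emph{Teichm\"uller disk}. This disk is the complexification of the geodesic.

\section{Submetries}

A map $f$ between metric spaces is a \emph{submetry} if it sends the closed ball of radius $r$ about $x$ onto the closed ball of radius $r$ about $f(x)$, for all $x$ and $r$. No smoothness is assumed.

A holomorphic map between complex Finsler manifolds is an \emph{isometric submersion} if $df^*$ is an isometric embedding of cotangent spaces at every point. The following maps have both properties.

\begin{examples}~\\
1. The maps $\T_{g,n}\to\T_{g,m}$ that forget $n-m\ge0$ marked points.\\
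2. The six maps $\T_{2,n}\to\T_{2,0}\cong\T_{0,6}\to\T_{0,5}$ composed of forgetful maps and the exceptional isomorphism.\\
3. Let $\widehat\Sigma\to\Sigma_{g,n}$ be a double cover, possibly disconnected, branched only over marked points. Choose a real symplectic basis $a_j,b_j$ of the anti-invariant part of $H_1(\widehat\Sigma;\R)$, assumed nonzero. For $X\in\T_{g,n}$ let $\omega_X$ be the anti-invariant holomorphic $1$-form on the cover with $a$-periods $(1,0,\dots,0)$. Then $\tau(X)=\int_{b_1}\omega_X$ maps $\T_{g,n}$ onto $\HH$.
\end{examples}

We call the maps in 1 and 2 \emph{standard projections}, and those in 3 \emph{period functions}. The latter go back to Kra \cite{Kr}; see also \cite{Mc}.

\section{Main results}

\subsection*{Holomorphic rigidity}
Antonakoudis proved that isometric embeddings between Teichm\"uller spaces are holomorphic or anti-holomorphic \cite{A1,A2}. We begin with the dual statement.

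\begin{thm}\label{t:hol}
Every submetry between Teichm\"uller spaces is, after composition with an orientation-reversing mapping class if necessary, a holomorphic isometric submersion.
\end{thm}

\subsection*{Classification}
In dimension two or more the target may be arbitrary.

\begin{thm}\label{t:forget}
Let $N$ be a complex Finsler manifold of dimension at least two. Every holomorphic isometric submersion $\T_{g,n}\to N$ is a standard projection followed by a locally isometric local biholomorphism.
\end{thm}

\begin{thm}\label{t:period}
Every holomorphic isometric submersion $\T_{g,n}\to\HH$ is a period function followed by an automorphism of $\HH$.
\end{thm}

A local isometry between Teichm\"uller spaces of equal dimension is a covering, by completeness, and hence a bijection. The three theorems therefore give a full list.

\begin{cor}\label{c:all}
Every submetry between finite-dimensional Teichm\"uller spaces is a standard projection or a period function, followed by a bijective isometry.
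\end{cor}

\subsection*{Retracts}
A Teichm\"uller disk is a holomorphic retract of $\T_{g,n}$ if all unmarked zeros of its quadratic differential have even order \cite{Kr,Mc}. Markovic found disks that are not retracts \cite{M2}, answering a question listed in \cite{A1}. Gekhtman and Markovic conjectured that the parity condition is also necessary, and proved this for $\T_{0,5}$ and $\T_{1,2}$ \cite{GM}.

Theorem~\ref{t:period} confirms the parity condition for maps that are isometric submersions everywhere. For a single disk it fails.

\begin{thm}\label{t:retract}
For each $n\ge3$, there is a Teichm\"uller disk in $\T_{1,n}$ that is a holomorphic retract and whose differential has three simple zeros at unmarked points.
\end{thm}

\subsection*{Remarks}~\\
1. Gekhtman and Greenfield proved Theorem~\ref{t:forget} for $N=\T_{h,m}$ with $h\ge1$ and $2h+m\ge5$. They conjectured it for all Teichm\"uller spaces of dimension at least two \cite{GG}. The case where $N$ is a bounded symmetric domain, in which no such map exists, is stated in \cite{A1}.\\
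2. Our use of equimeasurability in \S\ref{s:forget} follows \cite{M1,GG}. The limit under Dehn twists in \S\ref{s:period} is modelled on \cite{M2,GM}.\\
3. Theorem~\ref{t:retract} does not decide the conjecture of \cite{GM} for closed surfaces or in genus zero.

\section{Preliminaries in Teichm\"uller theory}

\subsection*{Geodesics}
See \cite{H} for background. The cotangent space at $X$ is the space $Q(X)$ of quadratic differentials with at most simple poles at the marked points and no other poles. Its norm is $\|q\|=\int_X|q|$, and it pairs with Beltrami differentials by $\langle q,\mu\rangle=\int_Xq\mu$. We view $q$ as the real covector $\re\langle q,\cdot\rangle$.

A unit differential, written locally as $q=(dx+i\,dy)^2$, generates the geodesic $X_t$ with differentials
\[
q_t=(e^tdx+ie^{-t}dy)^2 .
\]
Any two points lie on a unique geodesic, and it has this form. The norm is strictly convex, so $q$ is the only unit covector taking the value $1$ on the initial velocity.

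Earle proved that the distance is $C^1$ off the diagonal \cite{E}. It follows that the differential of $d(\cdot,X_{\pm1})$ at $X_0$ is $\mp q$.

\subsection*{Period coordinates}
A \emph{stratum} consists of the differentials with given orders at their zeros and marked points. Squares and non-squares are put in different strata.

Let $\widehat X\to X$ be the double cover on which $q=\omega^2$; it is disconnected if $q$ is a square. Let $Z\subset\widehat X$ be the preimage of the zeros and marked points. The class of $\omega$ in the anti-invariant cohomology $H^1_-(\widehat X,Z;\C)$ gives local holomorphic coordinates on the stratum. The group $\mathrm{GL}_2^+(\R)$ acts linearly on its real and imaginary parts, and the orbits project to Teichm\"uller disks.

Write $p$ for the projection to $H^1_-(\widehat X;\C)$, and $(\alpha,\beta)=\int_{\widehat X}\alpha\wedge\beta$ for the cup product of absolute classes. Then $\|q\|=\frac i4(\omega,\bar\omega)$.

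\begin{lem}\label{l:var}
Consider a path in a stratum through $(X,q)$, with velocity $\dot\omega$ in period coordinates and $\dot X$ in Teichm\"uller space. If $\psi\in Q(X)$ and $\psi/\omega$ is holomorphic on $\widehat X$, then
\[
\langle\psi,\dot X\rangle=\tfrac i4(\psi/\omega,\dot\omega).
\]
\end{lem}

\begin{proof}
Represent $\dot\omega$ by a closed anti-invariant form $\eta$ vanishing near $Z$. The flat structures $\omega+s\eta$ realise the path to first order, so $\dot X$ is the Beltrami differential $\eta^{0,1}/\omega$. Its pairing with $\psi$ is $\frac i4\int_{\widehat X}(\psi/\omega)\wedge\eta$.
\end{proof}

For a period function, take $\psi=q=\omega_X^2$. The bilinear relations give $q=\frac i4d\tau$ and $\|q\|=\frac12\im\tau$. Thus $\|d\tau\|=2\im\tau$, so $\tau$ is an isometric submersion. By the Schwarz lemma it maps the disk generated by $q$ isometrically onto $\HH$, so it is also a submetry.

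\section{Holomorphic rigidity}

This section is devoted to Theorem~\ref{t:hol}. Fix a submetry $f\colon\T\to\T'$ between Teichm\"uller spaces.

\subsection*{Outline of the proof}
The geodesics generated by the differentials $e^{i\theta}q'$ at $f(X)$ are the diameters of one Teichm\"uller disk. Each lifts to a geodesic through $X$, and each lift has its own complexification $D_\theta$. We must show that the family $D_\theta$ is trivial.

In \cite{A1} the analogous disks assemble into a holomorphic map of the bidisk, to which Sullivan's rigidity theorem applies. Here the lifts are not known to lie in a totally geodesic surface. We instead compare the rate at which they spread apart with the rate downstairs. Equality in the Cauchy--Schwarz inequality then plays the role of Sullivan's theorem.

\subsection*{Lifting geodesics}
The first step adapts a regularity argument from Riemannian geometry \cite{BG}.

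\begin{lem}\label{l:lift}
The map $f$ is $C^1$, and $df^*\colon Q(f(X))\to Q(X)$ is a real-linear isometric embedding. For every unit $q'$, the map $f$ sends the geodesic generated by $df^*q'$ isometrically to the geodesic generated by $q'$.
\end{lem}

\begin{proof}
Let $c$ be the geodesic generated by $q'$. For $R>0$ choose points $X^\pm$ at distance $R$ from $X$ with $f(X^\pm)=c(\pm R)$. As $f$ is $1$-Lipschitz, $d(X^-,X^+)=2R$. So $X$ is the midpoint of a segment that maps isometrically onto $c([-R,R])$. Letting $R\to\infty$ gives a geodesic $\gamma$ with $\gamma(0)=X$ and $f\circ\gamma=c$. Let $q$ generate $\gamma$.

For every $X'$ we have
\[
2-d(X',\gamma(-1))\le d(f(X'),c(1))\le d(X',\gamma(1)).
\]
At $X$ both bounds equal $1$ and have differential $-q$. Hence the middle term is differentiable at $X$, with differential $-q$.

As $q'$ runs over a real basis, the functions $d(\cdot,c(1))$ form a $C^1$ chart at $f(X)$. So $f$ is differentiable at $X$, and the chain rule gives $df^*q'=q$ for every unit $q'$. In particular $\gamma$ is unique. A limit of lifts is a lift, so $df^*$ is continuous.
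\end{proof}

\subsection*{Proof of Theorem~\ref{t:hol}}
Fix $X$ and a unit $q'\in Q(f(X))$, and put $q=df^*q'$ and $\psi=df^*(iq')$. We claim that $\psi=\pm iq$.

The differentials $q^\theta=\cos\theta\,q+\sin\theta\,\psi$ lie in a single stratum for $\theta$ outside a finite set. The claim is unchanged if $q'$ is rotated. We may therefore assume that $q^\theta$ stays in one stratum for $\theta$ near $0$.

Let $(X_t,q_t)$ and $(Y_t,q_t')$ be the geodesics generated by $q$ and $q'$. By Lemma~\ref{l:lift}, $q_t=df^*q_t'$. Put
\[
\psi_t=df^*(iq_t'),\qquad \phi_t=\psi_t/q_t=A_t+iB_t .
\]
Identify all the $X_t$ by the Teichm\"uller maps. Then $dA=|q_t|=dx\,dy$ is a fixed probability measure.

\smallskip\noindent\textbf{Step 1.} \emph{We have $\int B_t^2\,dA\le1$.}
Since $\|q_t\pm\epsilon\psi_t\|=\sqrt{1+\epsilon^2}$,
\[
\int\frac{|1+\epsilon\phi_t|+|1-\epsilon\phi_t|-2}{\epsilon^2}\,dA=\frac{2\sqrt{1+\epsilon^2}-2}{\epsilon^2}.
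\]
The integrand is nonnegative and tends to $B_t^2$ as $\epsilon\to0$. Fatou's lemma gives the bound.

Near a pole of order $j$, choose a coordinate $w$ with $\phi_t=w^{-j}$. Then $B_t^2=|\phi_t|^2\sin^2(j\arg w)$, and $dA$ is comparable to a radial measure. Hence $\int|\phi_t|^2dA<\infty$ as well. So the meromorphic form $\psi_t/\omega_t$ is square-integrable, and therefore holomorphic.

\smallskip\noindent\textbf{Step 2.} \emph{For $t\ne0$ we have $\int B_0B_t\,dA=1$.}
Let $X_t^\theta$ be the geodesic generated by $q^\theta$, and let a dot denote $\partial/\partial\theta$ at $\theta=0$. For fixed $t$, the corresponding differentials form a smooth path in a stratum. The absolute class $p(\dot\omega_0)$ is represented by the holomorphic form $\frac12\phi_0\omega_0$. Since $\omega_t=e^tdx+ie^{-t}dy$, the class $p(\dot\omega_t)$ is represented by the closed $L^2$ form
\[
\tfrac12e^t\re(\phi_0\omega_0)+\tfrac i2e^{-t}\im(\phi_0\omega_0)
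=\tfrac12(A_0+iB_0\cosh2t)\,\omega_t-\tfrac i2B_0\sinh2t\;\bar\omega_t .
\]
Lemma~\ref{l:var} now gives
\begin{equation}\label{e:spread}
\re\langle\psi_t,\dot X_t\rangle=\tfrac12\sinh2t\int B_0B_t\,dA .
\end{equation}
The geodesic $f(X_t^\theta)$ is generated by $e^{i\theta}q'$. The same computation in $\T'$, where $\phi_t\equiv i$, gives $\re\langle iq_t',\dot Y_t\rangle=\frac12\sinh2t$. By the chain rule this equals the left side of \eqref{e:spread}.

\smallskip\noindent\textbf{Step 3.} \emph{The function $\phi_0$ is constant.}
Steps 1 and 2 give $\int(B_t-B_0)^2dA\le0$. So $B_0=B_t$ is harmonic on every $X_t$, away from the singular points of $q$. That is,
\[
e^{-2t}\partial_x^2B_0+e^{2t}\partial_y^2B_0=0\qquad\text{for all }t.
\]
Thus $\partial_x^2B_0=0$. In the flat coordinate $z=x+iy$, the holomorphic function $d^2\phi_0/dz^2$ is then real, so $\phi_0$ is locally a polynomial in $z$. The flat coordinate is bounded on a slit neighbourhood of each singular point. Hence $\phi_0$ has no poles and is constant.

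\smallskip
Since $|\cos\theta+\phi_0\sin\theta|=1$ for all $\theta$, we get $\phi_0=\pm i$, as claimed. By continuity the sign is independent of $X$ and $q'$. So $f$ is holomorphic or anti-holomorphic, and Lemma~\ref{l:lift} completes the proof.\qed

\section{Forgetful maps}\label{s:forget}

We turn to Theorem~\ref{t:forget}. Let $f\colon\T_{g,n}\to N$ be a holomorphic isometric submersion and let $k=\dim N\ge2$. Write $V_X\subset Q(X)$ for the image of $df^*$.

\subsection*{Outline of the proof}
Along a fibre of $f$, the spaces $V_X$ are pulled back from one fixed Riemann surface. The fibre therefore lies in a Hurwitz space, and a dimension count leaves only the standard projections.

We use the following case of Rudin's theorem \cite{Ru}. If $m$ is a finite measure and $u_1,\dots,u_r\in L^1(m)$, then the function $c\mapsto\int|1+\sum c_ju_j|\,dm$ on $\C^r$ determines the push-forward of $m$ by $(u_1,\dots,u_r)$.

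\begin{lem}\label{l:cover}
Every nonempty open subset of a fibre of $f$ contains a connected open set $P\ne\emptyset$ with the following property. There are a compact Riemann surface $Y$, a finite set $B\subset Y$, and a holomorphic family of nonconstant maps $h_X\colon X\to Y$, $X\in P$, such that $V_X\subset h_X^*Q(Y,B)$. Moreover, every point over $B$ is ramified or marked.
\end{lem}

\begin{proof}
Pull back a basis of the cotangent space of $N$ to holomorphic sections $q_1,\dots,q_k$ of $V$ along the fibre. The norm of each linear combination is independent of $X$. Put $\phi=q_2/q_1$, which is nonconstant on each $X$. Apply Rudin's theorem to the measure $|q_1|$ and the functions $q_j/q_1$. It shows that each measure $\phi_*|q_j|$ on $\PP^1$ is independent of $X$.

The functions $\phi$ and $\rho_j=q_j/(d\phi)^2$ are meromorphic on the universal curve over the fibre. Their indeterminacy points have codimension two, so we can choose $P$ to avoid them. Shrinking $P$, choose a disk in $\C$ over which $\phi$ is unramified and has no marked points. Let $x_l(X,w)$ be the inverse branches of $\phi$ over this disk.

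The density $\sum_l|\rho_j(x_l(X,w))|$ of $\phi_*|q_j|$ does not depend on $X$. Its terms are plurisubharmonic in $X$, so each is pluriharmonic. A holomorphic function with pluriharmonic modulus is constant. Hence $\rho_j(x_l(X,w))$ does not depend on $X$.

It follows that the images of the maps $(\phi,\rho_1,\dots,\rho_k)\colon X\to(\PP^1)^{k+1}$ share an open piece. They are therefore one irreducible curve. Let $Y$ be its normalisation and let $h_X$ be the lifts.

Each $q_j=\rho_j(d\phi)^2$ is the pull-back of a fixed differential on $Y$. These differentials are integrable, so their poles are simple. Let $B$ be the set of their poles. At an unramified point over $B$ some $q_j$ has a pole, so that point is marked.
\end{proof}

\subsection*{Proof of Theorem~\ref{t:forget}}
Let $g'$ be the genus of $Y$, let $b=|B|$, and let $D=\deg h_X$. For $y\in B$, let $R_y$ be the total ramification over $y$ and let $n_y$ be the number of marked points over $y$. After shrinking $P$, these numbers are constant, and the remaining branch values are holomorphic functions on $P$. The total ramification is $R=2g-2-D(2g'-2)$.

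Up to countably many choices, $X\in P$ is determined by its branch values outside $B$ and the images of its marked points not over $B$. Hence
\[
3g-3+n-k=\dim P\le R+n-S,\qquad S=\sum_{y\in B}(R_y+n_y).
\]
Also $2\le k\le k':=\dim Q(Y,B)=3g'-3+b$. Together these give
\begin{equation}\label{e:count}
E:=g-1+(2D-3)(g'-1)+S-b\ \le\ k-k'\ \le\ 0 .
\end{equation}
Each point over $B$ is ramified or marked, so
\begin{equation}\label{e:local}
R_y+n_y\ge D/2,\qquad 2R_y+n_y\ge D .
\end{equation}
In particular $S\ge b$.

If $D=1$, then $E=0$. So $k=k'$ and $V_X=Q(X,B)$, where $B$ is a subset of the marked points.

Suppose $D\ge2$. If $g'\ge2$, then $E>0$. If $g'=1$, then $E\le0$ forces $g=1$. The cover is then unramified and $b\ge2$, so $S=Db$ and again $E>0$. Thus $g'=0$ and $b\ge5$, and \eqref{e:count} says $S\le b+2D-2-g$. By \eqref{e:local}, $S\ge bD/2$ and $S\ge bD-R$. These inequalities become
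\[
(b-4)(D-2)\le4-2g,\qquad (b-4)(D-1)\le g .
\]
So $D=2$, and $(g,b)$ is $(1,5)$, $(2,6)$ or $(2,5)$.

If $g=1$, there are only four branch values, so $S\ge6$ and $E=0$. Thus $B$ consists of the four branch values and one point with two marked preimages $x,x'$. Comparing dimensions gives $V_X=Q(X,\{x,x'\})$.

If $g=2$, then $S=b$ and $E=0$. So $B$ consists of five or six branch values of the hyperelliptic map, and $V_X=h_X^*Q(\PP^1,B)$.

In every case $V_X$ is the image of $d\pi^*$ for a standard projection $\pi$, and this holds on a dense set of $X$. There are finitely many $\pi$, and each equality defines an analytic subset of $\T_{g,n}$. So one of them holds everywhere. The fibres of $\pi$ are connected, hence $f=\iota\circ\pi$ with $\iota$ holomorphic. Both $df^*$ and $d\pi^*$ are isometries onto $V$, so $d\iota^*$ is a bijective isometry.\qed

\section{Period functions}\label{s:period}

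Here we establish Theorem~\ref{t:period}. In this section a \emph{submersion} is a holomorphic isometric submersion $\Phi\colon\T_{g,n}\to\HH$. Put $q_\Phi=i\,d\Phi$, so that $\|q_\Phi\|=2\im\Phi$. The graph $\Lambda_\Phi$ of $q_\Phi$ is closed in the bundle of quadratic differentials.

Outside a proper analytic subset, $q_\Phi$ lies in one stratum, its \emph{generic stratum}. Let $U_\Phi\subset\T_{g,n}$ be the open set where it does.

\subsection*{Outline of the proof}
The graph $\Lambda_\Phi$ is linear in period coordinates. If $q_\Phi$ has no simple unmarked zeros, this identifies $\Phi$. Otherwise we find another submersion whose graph contains a real path along which two singular points collide. Complexifying the parameter and going around the collision gives a contradiction.

We will use four known facts.
\begin{enumerate}
\item[(F1)] A closed $\mathrm{GL}_2^+(\R)$-invariant subset of a stratum over moduli space is a finite union of immersed submanifolds. In period coordinates, each is locally a complex subspace defined over $\R$ \cite{EMM}, and its image under $p$ is symplectic \cite{AEM}. (These results are applied to the double covers, with marked points.)
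\item[(F2)] Over moduli space, a stratum of non-squares with no zero of order greater than two is connected \cite{L,CM}.
\item[(F3)] Every list of orders $\ge-1$ with sum $4g-4$ is realised by a non-square. The only exceptions, after deleting entries equal to $0$, are $\emptyset$, $(1,-1)$, $(3,1)$ and $(4)$ \cite{MS}.
\item[(F4)] Every nonempty stratum contains a surface made of one horizontal cylinder and its boundary \cite{Z}.
\end{enumerate}

\subsection*{Linearity}

\begin{lem}\label{l:linear}
In the generic stratum of $\Phi$, unmarked zeros have order $1$ or $2$, and marked points have order $-1$ or $0$. Over $U_\Phi$ there is a locally constant Lagrangian subspace $L\subset H^1_-(\widehat X;\R)$ such that $p(\im\omega)\in L$ and $\Lambda_\Phi$ is locally an open subset of $\omega+p^{-1}(L\otimes\C)$.
\end{lem}

\begin{proof}
Let $\omega(X)$ be the period vector of $q_\Phi(X)$. Lemma~\ref{l:var} gives
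\begin{equation}\label{e:dphi}
d\Phi=\tfrac14(\omega,d\omega).
\end{equation}
This form is closed, so $L_X=p(d\omega(T_X))$ is isotropic. Applying $\partial$ to $2\im\Phi=\frac i4(\omega,\bar\omega)$ and using \eqref{e:dphi} gives
\begin{equation}\label{e:real}
(\omega-\bar\omega,\,d\omega)=0 .
\end{equation}
This identity is holomorphic in $(X,\overline X)$, so it remains true when $\bar\omega$ is evaluated at a nearby point $X'$. Differentiating in $X'$ shows that $\overline{L_{X'}}\subset L_X^\perp$.

Give each zero or marked point $x$ the weight $w_x=\frac12$ if its order is odd and $w_x=1$ if it is even. Put $m_x=1$ if $x$ is marked and $m_x=0$ otherwise. Whether or not $q$ is a square,
\[
\dim\ker p+\tfrac12\dim H^1_-(\widehat X)=g-1+\sum w_x .
\]
The difference between $3g-3+n$ and this number is
\[
\sum_x\left(\tfrac12\operatorname{ord}_xq+m_x-w_x\right).
\]
Each term is nonnegative, and vanishes exactly for the orders in the statement.

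On the other hand, $d\omega$ is injective and $L_X$ is isotropic, so the difference is at most zero. Hence all terms vanish, $L_X$ is Lagrangian, and the image of $d\omega$ is $p^{-1}(L_X)$. Now $\overline{L_{X'}}=L_X$ for all nearby $X$ and $X'$, so $L_X$ is real and locally constant. Finally \eqref{e:real} gives $p(\im\omega)\in L^\perp=L$.
\end{proof}

\subsection*{The even case}
Suppose the generic stratum has no simple unmarked zero. Then $\widehat X\to X$ is branched only over marked points.

Near a point of $U_\Phi$, the periods of $\omega$ on the cycles annihilated by $L$ are constant and real. They do not all vanish, since $\omega\ne0$. Choose a symplectic basis whose $a$-cycles span this Lagrangian and have periods $(1,0,\dots,0)$. Let $\tau$ be the resulting period function.

By \eqref{e:dphi}, $d\Phi=d\tau/4$. Also $\im\Phi=\frac12\|q\|=\frac14\im\tau$. So $\Phi-\tau/4$ is a real constant on an open set, and hence everywhere.

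\subsection*{The odd case}
It remains to exclude simple unmarked zeros. Suppose they occur in the generic stratum of some submersion. Among all such generic strata, let $\mathcal Q$ have the most simple unmarked zeros. We allow the marked points to be relabelled.

\begin{lem}\label{l:all}
Every differential in $\mathcal Q$ equals $q_\Phi(X)$ for some submersion $\Phi$. Whenever $q_\Phi(X)\in\mathcal Q$, we have $X\in U_\Phi$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:linear}, a differential near $\mathcal Q$ but not in it arises by splitting double zeros or regular marked points. This creates more simple unmarked zeros. The second claim follows by maximality.

Let $\mathcal C$ be the union of all the graphs $\Lambda_\Phi$. It is invariant under mapping classes. Composing with automorphisms of $\HH$ shows that it is invariant under $\C^*$. By Montel's theorem it is closed in the nonzero differentials.

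By the Schwarz lemma, $\Phi$ is an isometry on the disk generated by $q_\Phi(X)$. Along that disk $d\Phi$ must then be proportional to the differential generating it. So $\mathcal C$ is $\mathrm{GL}_2^+(\R)$-invariant.

By (F1) and Baire's theorem, an open piece of some $\Lambda_\Phi$ lies in a locally linear submanifold $\mathcal M\subset\mathcal C\cap\mathcal Q$. Its tangent space contains $p^{-1}(L)$. A symplectic subspace containing a Lagrangian is the whole space, so $\mathcal M$ is open in $\mathcal Q$. Since $\mathcal C$ is closed and the other submanifolds in (F1) are either open or of lower dimension, $\mathcal C$ contains a component of $\mathcal Q$. By (F2) it contains $\mathcal Q$.
\end{proof}

Next we construct a collision. If $\mathcal Q$ has two simple unmarked zeros, replace them by one double zero. Otherwise replace its simple zero and one pole by a regular marked point. By (F3), the new orders define a nonempty stratum $\mathcal Q_0$ of non-squares, and $\dim\mathcal Q_0=\dim\mathcal Q-1$.

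By (F4), choose a one-cylinder differential $(X_0,q_0)\in\mathcal Q_0$. Adjusting the edge lengths, height and twist, we may take its periods in $\mathbb Q[i]$. Let $x_0$ be the new point. For nearby differentials, a small circle around $x_0$ and the core curve of the cylinder define anti-invariant cycles $\nu$ and $\gamma$. Put $t=\int_\nu\omega$.

Near $x_0$, such a differential has the form
\[
(w^2-\eta)\,u(w)\,dw^2\qquad\text{or}\qquad w^{-1}(w-\eta)\,u(w)\,dw^2,
\]
with $u$ a unit. Thus $t$ is $\eta$ times a nonvanishing holomorphic function. By the Picard--Lefschetz formula, a loop around $t=0$ acts on homology by a nonzero power of the transvection along $\nu$.

\begin{lem}\label{l:path}
There is a path $q_\epsilon\in\mathcal Q$, defined for small $\epsilon>0$ and tending to $q_0$, along which only $x_0$ splits. Its periods are $\omega_\epsilon=\omega_0+i\epsilon\delta$, where:
\begin{enumerate}
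\item $\omega_0$ has periods in $\mathbb Q[i]$, and $p(\im\omega_0)$ is a multiple of the Poincar\'e dual of $\gamma$;
\item $\delta$ is real and rational, with $\delta(\nu)=1$ and $\delta(\gamma)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal S$ be the set of differentials near $q_0$ for which no point other than $x_0$ splits. It is cut out by one equation for each other double zero and each other regular marked point. So its components have dimension at least $\dim\mathcal Q$. Its intersection with $\{t=0\}$ lies in $\mathcal Q_0$, and the rest lies in $\mathcal Q$.

Complete $\nu$ to a rational basis $\nu,c_1,\dots,c_r$ of the anti-invariant relative homology. For suitable constants $m_j$, the functions
\[
z_j=\int_{c_j}\omega-m_j\,t\log t
\]
are single-valued on $\mathcal S\setminus\{t=0\}$. They extend continuously to $t=0$, where they are period coordinates on $\mathcal Q_0$.

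Hence $(t,z)$ is holomorphic on the normalisation of $\mathcal S$, with an isolated fibre over $(0,z(q_0))$. It restricts to a finite map onto a neighbourhood of that point. Off $t=0$ it is unbranched, because periods are coordinates on $\mathcal Q$. So every path in $\{t\ne0\}$ tending to $(0,z(q_0))$ lifts, near its end, to a path tending to $q_0$.

Define $\omega_0$ by $\omega_0(\nu)=0$ and $\omega_0(c_j)=z_j(q_0)$. Its imaginary part counts crossings of the cylinder, weighted by the height, which gives (1). The period of $\nu$ is nonzero off $t=0$ and tends to zero, while that of $\gamma$ does not. So $\nu$ and $\gamma$ are independent, and we can choose $\delta$ as in (2). The periods $\omega_0+i\epsilon\delta$ define a path of the kind just considered.
\end{proof}

\subsection*{Proof of Theorem~\ref{t:period}}
Fix a small rational $\epsilon>0$. Then $(X_\epsilon,q_\epsilon)$ is square-tiled, so its horizontal direction decomposes into cylinders with rational moduli. Since $\delta(\gamma)=0$, one of these has core curve $\gamma$. Let $\delta_j$ be the Poincar\'e duals of their anti-invariant core cycles.

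Some element of the horocycle flow $\omega\mapsto\omega+s\im\omega$ acts on $q_\epsilon$ as a positive multitwist $M$ in these cylinders. On $H^1_-(\widehat X;\R)$ this multitwist acts by $1\pm K$, where
\[
Kx=\sum_j n_j\,(x,\delta_j)\,\delta_j,\qquad n_j>0 .
\]

By Lemma~\ref{l:all}, choose $\Phi$ with $q_\Phi(X_\epsilon)=q_\epsilon$, and let $L$ be its Lagrangian. By Lemma~\ref{l:linear}, the closed set $\Lambda_\Phi$ contains the whole horocycle through $q_\epsilon$. So the submersions
\[
\Phi_l=\Phi\circ M^l-\re\Phi(M^lX_\epsilon)
\]
all satisfy $q_{\Phi_l}(X_\epsilon)=q_\epsilon$. Their Lagrangians at $X_\epsilon$ are $(1\mp lK)L$.

A subsequence converges to a submersion $\Psi$, and $X_\epsilon\in U_\Psi$ by Lemma~\ref{l:all}. The derivatives of the sections $q_{\Phi_l}$ converge, so the Lagrangian of $\Psi$ is $L'=\lim(1\mp lK)L$. This limit is $K$-invariant. For $x\in L'$ we get
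\[
0=(x,Kx)=\sum n_j(x,\delta_j)^2 .
\]
So every $\delta_j$ lies in $L'^\perp=L'$, and in particular $p(\im\omega_0)\in L'$. Since also $p(\im\omega_\epsilon)\in L'$, we conclude that $p(\delta)\in L'$.

By Lemmas~\ref{l:linear} and~\ref{l:all}, the closed set $\Lambda_\Psi$ now contains $q_{\epsilon'}$ for all $0<\epsilon'\le\epsilon$. Therefore $q_\Psi(X_0)=q_0$. The function $t\circ q_\Psi$ is holomorphic near $X_0$, vanishes at $X_0$, and is not identically zero. By the identity theorem no point other than $x_0$ splits there. So, near $X_0$, the set $U_\Psi$ is the complement of the zero set of this function.

Take a small loop in $U_\Psi$ around this zero set. Its monodromy is a nonzero power of the transvection along $\nu$, and it preserves $L'$. A Lagrangian preserved by such a map vanishes on $\nu$, by the argument just used for $K$. This contradicts $\delta(\nu)=1$. So only the even case occurs.\qed

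\section{A retract with simple zeros}

Finally we construct the example in Theorem~\ref{t:retract}. A differential on a surface in $\T_{1,3}$ also generates a disk in $\T_{1,n}$, which the forgetful map sends isomorphically to the original one. So it suffices to take $n=3$.

\subsection*{Outline of the proof}
A torus with three marked points is a plane cubic together with a transverse line. The discriminant of this pair is a square minus a cube, so it is also the discriminant of a second cubic polynomial. The roots of that polynomial define the retraction.

\subsection*{The disk}
Consider the Hesse cubics and the lines
\[
E_m\colon\ x^3+y^3+z^3+6mxyz=0,\qquad \ell\colon\ ax+by+cz=0 .
\]
The curve $E_m$ is smooth exactly when $1+8m^3\ne0$.

The map $(x:y)\colon E_0\to\PP^1$ has degree three and is totally ramified over three points. Its other fibres are cut out by the lines with $c=0$ and $a^3\ne b^3$. Mark the three points of such a fibre, and let $a/b$ range over the universal cover $\HH$ of $\PP^1\setminus\{a^3=b^3\}$. This gives a holomorphic map $j\colon\HH\cong\T_{0,4}\to\T_{1,3}$.

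On $\PP^1$, take the differential with simple poles at the three branch values and at the image of the marked fibre. Its pull-back to $E_0$ has simple poles at the marked points and simple zeros at the three ramification points, which are unmarked. Teichm\"uller maps lift to Teichm\"uller maps, so $j$ is the disk generated by this pull-back. Its double cover is the genus four surface studied by Forni and Matheus \cite{FM}.

\subsection*{The discriminant}
The next lemma writes the dual curve of $E_m$ in torus form. The existence of such forms is known; see for instance \cite{To}.

\begin{lem}\label{l:disc}
Put
\[
H=ab+2mc^2,\qquad G=a^3+b^3-12m^2abc-(1+16m^3)c^3 .
\]
Then $\ell$ meets $E_m$ in three distinct points if and only if
\[
\Delta:=G^2-4(1+8m^3)H^3\ne0 .
\]
\end{lem}

\begin{proof}
First let $c=1$, and write $r=ab$ and $s=r+2m$. Substituting $z=-ax-by$ gives the binary cubic $Ax^3+3Bx^2y+3Cxy^2+Dy^3$, where
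\[
A=1-a^3,\qquad B=-as,\qquad C=-bs,\qquad D=1-b^3 .
\]
With $v=AD$, its discriminant is a nonzero constant times
\begin{align*}
&A^2D^2-6ABCD+4AC^3+4B^3D-3B^2C^2\\
&\qquad=v^2-6rs^2v-4s^3(1-r^3-v)-3r^2s^4\\
&\qquad=(v-3rs^2+2s^3)^2-4s^3\bigl(1+(s-r)^3\bigr).
\end{align*}
Here $s=H$, $s-r=2m$ and $v-3rs^2+2s^3=-G$, so this is $\Delta$.

If $c=0$, put $(x,y)=(bu,-au)$. The cubic becomes $z^3-6mab\,u^2z+(b^3-a^3)u^3$. Its discriminant is a nonzero constant times $(a^3-b^3)^2-32m^3a^3b^3=\Delta$.
\end{proof}

\subsection*{Proof of Theorem~\ref{t:retract}}
For $X\in\T_{1,3}$, the divisor of the three marked points embeds $X$ as a plane cubic. The marked points are then cut out by a transverse line.

A smooth cubic can be put in Hesse form, and each way of doing so is determined by matching its nine flexes with the base points of the pencil \cite{AD}. The flexes stay distinct and move holomorphically. So these choices form a finite unbranched cover of $\T_{1,3}$, which is trivial because $\T_{1,3}$ is simply connected. We obtain a holomorphic map $X\mapsto(m,\ell)$. Choose it to agree with the description of the disk $j$ at one point; it then agrees along all of $j$.

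Choose a holomorphic cube root $\alpha$ of $1+8m^3$, equal to $1$ on the disk. The polynomial
\[
w^3-3\alpha Hw+G
\]
has discriminant $-27\Delta$, which never vanishes by Lemma~\ref{l:disc}. Rescaling $(a,b,c)$ multiplies its three roots by a common factor. After ordering the roots, we get a holomorphic function
\[
\lambda=\frac{w_3-w_1}{w_2-w_1}\colon\ \T_{1,3}\to\C\setminus\{0,1\}.
\]
Lift it to $\Phi\colon\T_{1,3}\to\HH$.

On the disk $m=c=0$, and the polynomial is $w^3-3abw+a^3+b^3$. Its roots are $-(\zeta^la+\zeta^{-l}b)$ for $l=0,1,2$, where $\zeta=e^{2\pi i/3}$. Their differences are nonzero multiples of the three linear factors of $a^3-b^3$. So $\lambda$ is a M\"obius function of $a/b$ that sends $\{a^3=b^3\}$ to $\{0,1,\infty\}$.

Thus $\lambda\circ j$ is a universal covering, and $\Phi\circ j$ is an automorphism of $\HH$. The map $j\circ(\Phi\circ j)^{-1}\circ\Phi$ is the required retraction.\qed

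\section{Final remarks}

The results above leave three natural problems open.

\subsection*{Questions}~\\
\noindent\textbf{1.} Which Teichm\"uller disks with unmarked zeros of odd order are holomorphic retracts? Is there one in $\T_{g,0}$, or one with an unmarked zero of order three?

\noindent\textbf{2.} What are the submetries from $\T_{g,n}$ onto arbitrary metric spaces? Half the logarithm of the extremal length of a measured foliation is a submetry onto $\R$. Is every quotient of real dimension at least three, with connected fibres, given by a standard projection?

\noindent\textbf{3.} Does Corollary~\ref{c:all} have an analogue for surfaces of infinite type?

\end{document}
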